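\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\G}{\Gamma}
\newcommand{\tG}{\tilde\Gamma}
\newcommand{\K}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\ym}{y_{\min}}
\newcommand{\pv}{\mathrm{p.v.}\!}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Vortex sheets and Moore's singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1979 D.~Moore predicted, by a formal computation, that a flat vortex sheet with a sinusoidal perturbation of amplitude $\varepsilon$ acquires infinite curvature at a time of order $\log(1/\varepsilon)$, while its slope is still small. We prove this for the full Birkhoff--Rott equation, with Moore's formula for the time and his exponent $3/2$. The same singularity appears for every small trigonometric polynomial perturbation whose top harmonic has an unstable component, and it is stable under analytic perturbations of the data. The proof follows a fold of the complex characteristics until it meets its mirror image on the real axis.
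\end{abstract}

\tableofcontents

\section{Introduction}

A vortex sheet in a planar ideal fluid is a curve across which the tangential velocity jumps. An analytic sheet exists for a short time, and the basic question is how it breaks down. In this paper we answer this question for small periodic perturbations of a flat sheet.

Izosimov and Khesin \cite{IK} identified flows with vortex sheets with geodesics on a groupoid. In their picture an irrotational sheet moves as a Newtonian particle on the space of smooth hypersurfaces, a plane-parallel flow is an equilibrium, and the Kelvin--Helmholtz instability is one of the intended applications. Whether and how this instability drives a trajectory out of the space of smooth curves is a problem going back to Birkhoff \cite{Bi}.

In 1979 Moore \cite{Mo79} proposed an answer. For the initial sheet $\G+i\varepsilon\sin\G$ he summed the leading terms of a perturbation series. He found that the curvature should become infinite, with a singularity of exponent $3/2$, at a time close to the solution $T$ of
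\begin{equation}\label{moore}
1+\tfrac12T+\log T=\log(4/\varepsilon).
\end{equation}
This picture is supported by computations \cite{MBO,Kr,Sh} and by matched asymptotics \cite{CBT}, but to our knowledge it has not been proved, even as regards the finiteness of the lifespan. Below we prove it. In the language of \cite{IK}, the trajectory leaves the space of $C^2$ curves in finite time while it is still $C^1$-close to the equilibrium.

\subsection{Formation of the singularity}

Parametrize the sheet by its circulation, $\G\mapsto z(t,\G)\in\mathbb C$, so that its strength is $1/|z_\G|$. If $z-\G$ has period $2\pi N$, the Euler equation reduces to the \emph{Birkhoff--Rott equation}
\begin{equation}\label{BR}
\partial_t\bar z(t,\G)=\frac1{2\pi i}\,\pv\int_0^{2\pi N}\K\big(z(t,\G)-z(t,\tG)\big)\,d\tG,
\qquad \K(w)=\frac1{2N}\cot\frac w{2N}.
\end{equation}
The flat sheet $z=\G$ is a steady solution. The unstable component of a small perturbation $\varphi$ is the real function $\Im\varphi'-\Re\varphi'$. Our first main result is the following.

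\begin{theorem}\label{thm1}
Let $\varphi$ be a complex trigonometric polynomial of degree $N\ge1$ such that the coefficient $\gamma$ of $e^{-iN\G}$ in $\Im\varphi'-\Re\varphi'$ is non-zero. For small $\varepsilon>0$ define $T$ by
$$1+\tfrac12T+\log T=\log\frac2{\varepsilon|\gamma|}.$$
Then the solution of \eqref{BR} with $z(0,\G)=\G+\varepsilon\varphi(\G)$ has the following properties.
\begin{enumerate}
\item It is analytic up to a time $T_*=T/N+O(1/T)$ and extends continuously to $t=T_*$. On $[0,T_*]$ one has $\|z_\G-1\|_{C^{1/2}}=O(1/T)$.
\item At time $T_*$ it is analytic except at a non-empty set of at most $N$ points modulo $2\pi$. At each such point $\G_*$, as $\G\to\G_*\pm0$,
\begin{equation}\label{threehalves}
z(T_*,\G)=z_*+p_*(\G-\G_*)\Big(1+\tfrac43(1-i)\,c_\pm|\G-\G_*|^{1/2}+o\big(|\G-\G_*|^{1/2}\big)\Big).
\end{equation}
Here $p_*=1+O(1/T)$, and the constants $c_\pm=\sqrt N\,T^{-1}(1+O(1/T))$ are real.
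\end{enumerate}
\end{theorem}

Thus the curvature is infinite at $\G_*$, and the strength has a square-root cusp there. The condition $\gamma\ne0$ is open and dense among polynomials of degree $N$. Furthermore, the singularity is stable and has a universal profile.

\begin{theorem}[\bf =Theorem \ref{main}]\label{thm2}
The conclusions of Theorem \ref{thm1} persist under all sufficiently small periodic perturbations of the data that are holomorphic in the strip $|\Im\G|\le(T/2+2)/N$. For each singular point there is a complex constant $c\ne0$ such that, as $(t,\G)\to(T_*,\G_*)$,
\begin{equation}\label{profile}
\frac{z_{\G\G}}{z_\G}=(i-1)\Im\frac{c}{\sqrt w}+o\big(|w|^{-1/2}\big),
\qquad w=\frac{T_*-t}{2|p_*|^2}+i(\G-\G_*).
\end{equation}
In particular, the maximal curvature grows like $(T_*-t)^{-1/2}$.
\end{theorem}

\begin{remark}
By the regularity theorems of Lebeau \cite{Le} and Wu \cite{Wu}, a sheet with H\"older continuous tangent and H\"older continuous non-vanishing strength on an open time interval is analytic there. So our solutions have no continuation of this kind beyond $T_*$. Their continuations as weak solutions, cf.~\cite{De}, are expected to roll up into spirals. We do not address this question, nor the case of large perturbations.
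\end{remark}

\subsection{Examples}

\begin{example}
Moore's datum is $\varphi=i\sin\G$. Here $N=1$ and $\gamma=1/2$, so $T$ is given exactly by \eqref{moore}, and $T_*-T\to0$ as $\varepsilon\to0$. There is one singular point per period.
\end{example}

\begin{example}
The purely growing mode $\varphi=(1-i)\sin\G$, computed by Krasny \cite{Kr}, has $\gamma=-1$. The number $4$ in \eqref{moore} is then replaced by $2$.
\end{example}

\begin{example}
In \cite{MBO,Sh} the sheet is initially flat and has strength $1+\varepsilon\cos x$, so that $\G=x+\varepsilon\sin x$. This is not a trigonometric polynomial in $\G$. However, with $T$ as in \eqref{moore}, one has $\log z_\G=-\varepsilon\cos\G+O(T^{-2})$ for $|\Im\G|\le T/2+2$. Hence Theorem \ref{main} applies.
\end{example}

\subsection{Complex characteristic framework}

Let $X$ be the negative-frequency part of the unstable component of $\log z_\G$. High in the upper half-plane it approximately solves the complex Burgers equation $X_t=\frac i2(1+X)X_\G$. For Moore's datum this gives
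$$X=\tfrac\varepsilon2e^{-i\alpha}\qquad\text{on the line}\qquad \G=\alpha-\tfrac{it}2(1+X).$$
The map $\alpha\mapsto\G$ has a fold where $X=2/t$, and this fold reaches the real axis at time \eqref{moore}.

The true equation also contains a stable component, nonlocal terms, and the mirror image of the fold in the lower half-plane. At the moment of interest the two folds collide, so the mirror part is as large and as singular as $X$ itself. We deal with this in three steps. First, we write an exact diagonal system whose nonlocal terms are commutators. These gain almost half a derivative, which makes the collision subcritical. Second, we solve this system in a domain bounded by characteristics, which has corners pointing at the folds and never has to be continued around them. Third, we choose the corners by a degree argument, so that one of them reaches the real axis exactly when its Jacobian vanishes.

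\begin{remark}
Let us describe the closest earlier work. Local existence for analytic data is due to Sulem, Sulem, Bardos and Frisch \cite{SSBF}. Caflisch and Orellana \cite{CO86} proved existence up to a time that agrees with \eqref{moore} to leading order. Duchon and Robert \cite{DR} and Caflisch and Orellana \cite{CO89} obtained singular solutions by prescribing the singularity and solving backwards in time. That construction allows many exponents and does not decide what happens to a given datum. Some sheets stay smooth forever; see \cite{Cu} for recent examples.

The hyperbolic approximation in the complex plane is due to Moore \cite{Mo85} and was developed in \cite{CO86,CS}. The explanation of the exponent $3/2$ by a fold is in \cite{CEHL}, and the approach of the complex singularities to the real axis is analyzed formally in \cite{CBT}. We use these ideas, together with estimates along characteristics as in \cite{La} and a topological selection of parameters as in \cite{MZ}. What is new is the control of the full equation up to the collision.
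\end{remark}

\section{The Birkhoff--Rott equation in the complex domain}

\subsection{Stable and unstable variables}

We write $\G=x+iy$ and $f^*(\G)=\overline{f(\bar\G)}$. A tilde means evaluation at $\tG$, and integrals in $\tG$ are over one period. Put $p=z_\G$, $q=p^*$ and $P=\log p$. On the real axis write $P=\ell+i\theta$, and set
\begin{equation}\label{ab}
a=\theta-\ell,\qquad b=\theta+\ell,\qquad \lambda=\frac1{2pq}=\frac12e^{a-b},
\qquad\text{so that}\quad P=\frac{(i-1)a+(1+i)b}2.
\end{equation}
Let $|D|f=\frac1\pi\,\pv\int\K(\G-\tG)\tilde f_\G\,d\tG$. This operator multiplies $e^{i\xi\G}$ by $|\xi|$.

\begin{proposition}
An analytic solution of \eqref{BR} satisfies
\begin{equation}\label{real}
a_t=\lambda|D|a+F_a,\qquad b_t=-\lambda|D|b+F_b,
\end{equation}
where $F_a=-\Re F-\Im F$, $F_b=\Re F-\Im F$, and
\begin{equation}\label{F}
F(\G)=-\frac{\lambda}{\pi i}\int k(\G,\tG)\,\tilde P_\G\,d\tG,\qquad
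k(\G,\tG)=\frac{p^2}{\tilde p}\,\K(z-\tilde z)-\K(\G-\tG).
\end{equation}
The kernel $k$ has no pole on the diagonal.
\end{proposition}

\begin{proof}
Write $d\tG=d\tilde z/\tilde p$ in \eqref{BR}, differentiate in $\G$ and integrate by parts. This gives $q_t=\frac p{2\pi i}\,\pv\int\K(z-\tilde z)\,d(1/\tilde p)$. Dividing by $q$, we get $\ell_t-i\theta_t=i\lambda|D|P+F$. Now take real and imaginary parts.
\end{proof}

\subsection{The diagonal system}

Let $\Pi$ be the operator that keeps the negative frequencies and half of the mean, and let $\Pi^*=1-\Pi$. Suppose that $f$ is holomorphic between the real axis and a periodic contour $\cC$ below it. Then above $\cC$
\begin{equation}\label{cauchy}
\Pi^*f(\G)=-\frac1{2\pi i}\int_\cC\K(\G-\tG)\tilde f\,d\tG.
\end{equation}
Set $X=\Pi a$ and $Y=\Pi b$. These functions are holomorphic in the lower half-plane, and $a=X+X^*$, $b=Y+Y^*$. We call $X^*$ and $Y^*$ the \emph{mirror parts}.

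\begin{proposition}
With $\mu=-i\lambda$ one has
\begin{equation}\label{sys}
X_t+\mu X_\G=S_a,\qquad Y_t-\mu Y_\G=S_b,
\end{equation}
where $S_a=[\lambda,\Pi^*]|D|a+F_a-\Pi^*F_a$, $\ S_b=-[\lambda,\Pi^*]|D|b+F_b-\Pi^*F_b$, and
\begin{equation}\label{comm}
[\lambda,\Pi^*]f(\G)=-\frac1{2\pi i}\int\K(\G-\tG)(\lambda-\tilde\lambda)\tilde f\,d\tG.
\end{equation}
\end{proposition}

\begin{proof}
Apply $1-\Pi^*$ to \eqref{real}, and use $|D|a=iX_\G+\Pi^*|D|a$ and the same identity for $b$.
\end{proof}

These identities persist under analytic continuation in $\G$. Here $F_a,F_b$ are understood as linear combinations of $F$ and $F^*$. Up to sign, $F^*$ is given by \eqref{F} with $z^*,q,P^*$ in place of $z,p,P$. We call the solutions of $\dot\G=\mu$ \emph{descending} characteristics, and those of $\dot\G=-\mu$ \emph{ascending} characteristics.

The one result on vortex sheets that we use is the local existence theorem \cite{SSBF}, see also \cite{CO86}.

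\begin{theorem}\label{CK}
Suppose that $z(0,\cdot)-\G$ is periodic and holomorphic in a strip, and that $|z_\G-1|$ is sufficiently small there. Then \eqref{BR} has a unique analytic solution in the strip of half the width, on a time interval depending only on the width and the period.
\end{theorem}

\subsection{Moore data}

\begin{definition}\label{data}
Fix $A$ and $N$. For large $T$ put $\delta=1/T$ and $h=T/2+1$. An initial sheet of period $2\pi N$ is a \emph{Moore datum} if $P$ is holomorphic for $|y|\le h+1$ and
$$|P|\le A\delta\quad\text{for }|y|\le h+1,\qquad \big|X-2\delta e^{-i(\G-ih)}\big|\le A\delta^2\quad\text{for }y\le h+1.$$
\end{definition}

From now on the datum is of this kind, and $X_0,Y_0$ denote the initial values of $X,Y$. A constant is called \emph{absolute} if it depends only on $A$ and $N$. The mean of $P$ is $O(\delta^2)$, because the mean of $e^P$ is $1$. Hence \eqref{cauchy}, the Cauchy estimates and the Schwarz lemma in the variable $e^{-i\G/N}$ give, for $y\le h+\frac12$ and $n=0,1,2$,
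\begin{equation}\label{init}
\big|\partial_\G^n\big(X_0-2\delta e^{-i(\G-ih)}\big)\big|\le C_0\delta^2,\qquad
|\partial_\G^nY_0|\le C_0\big(\delta e^{(y-h)/N}+\delta^2\big),
\end{equation}
where $C_0$ is absolute.

\section{Kinematics of the characteristic domain}

\subsection{Labels, vertices and weights}

Let $v=(v_m)_{m\in\mathbb Z}$ be an $N$-periodic sequence of complex parameters with $|v_m|\le\delta^{1/2}$. Define
$$\alpha_m=2\pi m+ih+v_m,\qquad \cV=\{u:\ \Im u\le-|\Re u|/4\},\qquad \cA=\bigcup\nolimits_m(\alpha_m+\cV).$$

\begin{definition}
An \emph{extension} on a time interval starting at $0$ is an analytic solution of \eqref{BR} together with a continuation of $X,Y$ to regions $D_t=\{0\le y\le H_t(x)\}$, with the following properties.
\begin{enumerate}
\item The function $H_t$ is positive, periodic and Lipschitz. Its graph is the image of $\partial\cA$ under the flow of descending characteristics.
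\item The functions $X,Y$ are holomorphic inside $D_t$ and smooth in $(t,\G)$ up to the boundary.
\end{enumerate}
\end{definition}

In all our extensions $\mu$ is close to $-i/2$. So every point of $D_t$ lies on a unique descending characteristic starting in $\cA$. Its starting point $\alpha$ is the \emph{label} of the point. We write $J=\partial\G/\partial\alpha$, so that $\partial_\alpha=J\partial_\G$.

The \emph{vertices} of $D_t$ are the points $\sigma_m(t)=x_m+iy_m$ with labels $\alpha_m$. Put
$$j_m=\frac{y_m(t)}{y_m(0)},\qquad \Xi_m=J(t,\alpha_m)-j_m,\qquad \ym=\min_my_m.$$
If $\Xi_m$ stays small compared with $j_m$, the Jacobian at the vertex vanishes just when the vertex reaches the real axis. We use the weights
\begin{gather*}
d=\min\big\{1,\ \min_m(y_m+|x-x_m|+|y|)\big\},\qquad
E^2=\min\big\{1,\ \min_m(|\G-\sigma_m|+j_m^2)\big\},\\
g=e^{(y-\ym)/N},\qquad g_0=e^{-\ym/N}.
\end{gather*}
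In $D_t$, the weight $E^2$ measures the distance to the folds, and $d$ the distance to their mirror images.

\begin{definition}
An extension is \emph{$M$-regular} if the following bounds hold on every $D_t$:
\begin{align}
&H_t\text{ is $M$-Lipschitz},\qquad H_t(x)\ge d(t,x)/M,\tag{B1}\label{B1}\\
&E/M\le|J|\le ME,\qquad |J_\alpha|\le M,\tag{B2}\label{B2}\\
&|X|\le M\delta,\qquad|X_\alpha|\le M\delta,\qquad |X_{\alpha\alpha}|\le M\delta d^{-1/4},\tag{B3}\label{B3}\\
&|Y|\le M\delta,\qquad |Y_\G|\le M\delta d^{-1/4},\qquad |Y_{\G\G}|\le M\delta d^{-3/4}E^{-1}.\tag{B4}\label{B4}
\end{align}
\end{definition}

\begin{proposition}\label{boot}
There is an absolute constant $M$ with the following property for all sufficiently small $\delta$. Every $M$-regular extension that satisfies
\begin{equation}\label{mis}
|\Xi_m|\le2\delta^{1/4}j_m\qquad\text{for all }m
\end{equation}
is $M/2$-regular.
\end{proposition}

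The proof occupies the rest of this section and Sections \ref{sec:nonlocal} and \ref{sec:dyn}. There we consider an $M$-regular extension satisfying \eqref{mis}. The constants in $\lesssim$ and $O(\cdot)$ may depend on $A,N,M$, and $\delta$ is small in terms of these.

By the maximum principle the mirror parts are $O(\delta)$ for $y\ge0$. Hence on $D_t$ we have $P=O(\delta)$ and $\mu=-i/2+O(\delta)$. Consequently,
\begin{equation}\label{basic}
\dot\sigma_m=-\tfrac i2+O(\delta),\qquad t\lesssim T,\qquad j_m\lesssim\delta y_m,\qquad E\lesssim d^{1/2}.
\end{equation}
By \eqref{B1} we also have $H_t=\ym+O(1)$, so $g_0\le g\lesssim1$ on $D_t$.

\subsection{Integrals along characteristics}

\begin{lemma}\label{int}
Fix $\G\in D_t$, and let $s\ge0$ denote time counted backwards from $t$.
\begin{enumerate}
\item Along the descending characteristic through $(t,\G)$,
$$\int g_0\,d^{-\nu}ds\lesssim1\quad\text{for }\nu<1,\qquad \int g_0\,d^{-\nu}ds\lesssim d(t,\G)^{1-\nu}\quad\text{for }\nu>1.$$
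For real $\G$ the same holds along the line $(t-s,\G+is/2)$.
\item The ascending characteristic through $(t,\G)$ stays in the domain until it meets the real axis or the initial time. Along it $d$ stays comparable to $d(t,\G)$, and
$$\int gE^{-1}ds\lesssim d(t,\G)^{1/2},\qquad \int gE^{-3}ds\lesssim E(t,\G)^{-1}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
On the curves of the first statement $d$ is Lipschitz in $s$, and $\ym\ge s/3$. Therefore $d\gtrsim\min(1,d(t,\G)+s)$ and $g_0\le e^{-s/3N}$, which gives the claim.

The velocity of an ascending characteristic relative to the upper boundary is $i+O(\delta)$. So, traced backwards, it does not reach this Lipschitz graph. It meets the real axis after a time $s\le3\Im\G$, unless it reaches the initial time first. Meanwhile $y_m+|x-x_m|+y$ changes at the rate $O(\delta)$, so $d$ stays comparable to its initial value.

The difference $\zeta=\G-\sigma_m$ changes by $-is+O(\delta s)$. At $s=0$ it satisfies $\Im\zeta\le M|\Re\zeta|$ by \eqref{B1}. Hence $|\zeta(s)|\gtrsim|\zeta(0)|+s$. Since $j_m$ increases with $s$, we get $E^2\gtrsim\min(1,E(t,\G)^2+s)$. Finally, $g\lesssim e^{-s/2N}$, and $s\le3d(t,\G)$ whenever $d(t,\G)<1$. The two integral bounds follow.
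\end{proof}

\subsection{The model fold}

For $0<j\le1$ let
$$\Phi(u)=u-i(1-j)(e^{-iu}-1),\qquad \Phi'(u)=1-(1-j)e^{-iu}.$$
We will see that $\Phi$ approximates the map from labels to positions near a vertex.

\begin{lemma}\label{model}
Let $u\in\cV$ and $|\Re u|\le3.2$. Then, with numerical constants,
$$\Re\Phi'\asymp|\Phi'|\asymp\min(1,|u|+j),\qquad |\Phi|\asymp|u|\min(1,|u|+j),\qquad|\Re\Phi|\le4.2.$$
On the boundary $u=\xi-i|\xi|/4$ one has $\Re\,(d\Phi/d\xi)\ge c|\Phi'|$ and $\Im\Phi\ge\xi^2/40-Cj^2$.
\end{lemma}

\begin{proof}
We have $\Re\Phi'\ge1-(1-j)e^{\Im u}$ and $-\Im u\asymp|u|$, while $|\Phi'|\le\min(2,j+|u|)$. This gives the first claim. The second follows from $\Phi(u)=u\int_0^1\Phi'(su)\,ds$, and the third is clear.

On the boundary we may assume $\xi\ge0$ by symmetry. Then
$$\Re\frac{d\Phi}{d\xi}=1-(1-j)e^{-\xi/4}\big(\cos\xi-\tfrac14\sin\xi\big)\ge1-(1-j)e^{-\xi/4}\ge c|\Phi'|.$$
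Furthermore,
$$\Im\Phi=\big(1-\tfrac\xi4-e^{-\xi/4}\big)+e^{-\xi/4}(1-\cos\xi)-j\big(1-e^{-\xi/4}\cos\xi\big).$$
For $\xi\le3.2$ the three terms are at least $-\xi^2/32$, $\ 0.087\xi^2$ and $-Cj\xi$ respectively.
\end{proof}

\section{Estimates of the nonlocal terms}\label{sec:nonlocal}

\subsection{The mirror parts}

Let $W=\{|y|\le\kappa\,d(t,x)\}$, where $\kappa>0$ is small in terms of $M$, and let $\cC$ be the lower boundary of $W$. By \eqref{B1}, $X$, $Y$ and their mirror parts are all holomorphic in $W$, and even in the wedge of twice its width. On that wedge $E^2\gtrsim d$.

\begin{lemma}\label{mirror}
\begin{enumerate}
\item On $W\cup\{y\ge0\}$, for $n=1,2$,
$$|X^*|+|Y^*|\lesssim\delta g_0,\qquad |\partial_\G^nX^*|+|\partial_\G^nY^*|\lesssim\delta g_0d^{1/2-n},\qquad |Y^*_\G|\lesssim\delta g_0d^{-1/4}.$$
The same bounds hold for $X,Y$ on $W$.
\item On $D_t$, for $f=P,P^*,\lambda$,
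$$|f_\G|\lesssim\delta gE^{-1},\qquad|f_{\G\G}|\lesssim\delta gE^{-3},\qquad|f_\alpha|\lesssim\delta,\qquad|f_{\alpha\alpha}|\lesssim\delta d^{-1/2}.$$
\item Let $\G\in D_t\cup W$, $\tG\in\cC$ and $r=\min(1,|\G-\tG|)$. Then for the same $f$
$$|f-\tilde f|\lesssim\delta r^{1/2},\qquad z-\tilde z=\tilde p\,(\G-\tG)\big(1+O(\delta r^{1/2})\big),$$
and likewise for $z^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $X_\G=X_\alpha/J$ and $X_{\G\G}=(X_{\alpha\alpha}-J_\alpha X_\G)/J^2$. So \eqref{B2}--\eqref{B4} and \eqref{basic} bound the first derivatives of $X,Y$ in $\G$ by $O(\delta/E)$, and the second derivatives by $O(\delta/E^3)$.

These bounds improve by the factor $g$. Indeed, let $C$ be a large constant. If $\ym>C$, the line $y=\ym-C$ lies in $D_t$, and $E=d=1$ on it. The derivatives contain only negative frequencies, so below this line the Schwarz lemma supplies the factor $g$. Above the line, or if $\ym\le C$, we have $g\gtrsim1$.

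In particular, $|X_\G|\lesssim\delta g_0d^{-1/2}$ and $|Y_\G|\lesssim\delta g_0d^{-1/4}$ in the upper half of the doubled wedge. The Poisson integral carries these bounds from the real axis to the lower half-plane. The Cauchy estimates on discs of radius comparable to $d$ then bound the second derivatives.

It follows that $X,Y,P$ have oscillation $O(\delta g_0)$ on the real axis. Since the mean of $e^P$ is $1$, the mean of $P$ is $O(\delta g_0)$, and so are the means of $X,Y$. Reflection now gives the first statement.

The second statement follows from the above bounds, \eqref{ab}, and the formulas $\partial_\alpha=J\partial_\G$ and $\partial_\alpha^2=J^2\partial_\G^2+J_\alpha\partial_\G$. For $X_\alpha$ and $X_{\alpha\alpha}$ we use \eqref{B3} directly.

For the third statement, go from $\G$ vertically to $\cC$ and then along $\cC$ to $\tG$. This path has length $O(|\G-\tG|)$, and on it $|f_\G|\lesssim\delta\max(1,\max_m|\G-\sigma_m|^{-1/2})$. Integrating gives the bound on $f-\tilde f$ when $r<1$. For $r=1$ it follows from $P=O(\delta)$. Integrating $p$ along the same path gives the formula for $z-\tilde z$.
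\end{proof}

\subsection{The sources}

For $y\ge0$ and $\tG=\tilde x+i\tilde y\in\cC$, with $\tilde x$ in the period centered at $x$, we have
\begin{equation}\label{far}
r\gtrsim d(t,\G)+\min(1,|x-\tilde x|).
\end{equation}
Hence \eqref{cauchy} shows that, for $f$ holomorphic in $W$ and $n=0,1,2$,
\begin{equation}\label{proj}
|f|\le d^{-1/4}\ \text{ on }\cC\qquad\Longrightarrow\qquad|\partial_\G^n\Pi^*f|\lesssim d^{-1/4-n}\ \text{ for }y\ge0.
\end{equation}

\begin{proposition}\label{sources}
On $\cC$ one has $|F_a|+|F_b|\lesssim\delta^2g_0d^{-1/4}$. On $D_t$, for $S=S_a,S_b$,
\begin{gather}
|\partial_\alpha^nS|\lesssim\delta^2g_0\,d^{-1/4-n/2},\qquad n=0,1,2,\label{Salpha}\\
|S_\G|\lesssim\delta^2g_0\,d^{-3/4}E^{-1},\qquad|S_{\G\G}|\lesssim\delta^2g_0\,d^{-3/4}E^{-3}.\label{Sgamma}
\end{gather}
\end{proposition}

\begin{proof}
Move the contour in \eqref{F} and \eqref{comm} to $\cC$. The densities $P_\G$, $P_\G^*$, $|D|a$ and $|D|b$ are $O(\delta g_0d^{-1/2})$ on $\cC$. By Lemma \ref{mirror}(3), the kernels $k$ and $\K(\G-\tG)(\lambda-\tilde\lambda)$ are $O(\delta r^{-1/2})$. Moreover, for $\G\in D_t\cup\cC$,
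\begin{equation}\label{log}
\int_\cC r^{-1/2}\,\tilde d^{\,-1/2}\,|d\tG|\lesssim1+\log(1/d)\lesssim d^{-1/4}.
\end{equation}
This proves the bound on $\cC$.

Now let $\G\in D_t$ and fix $\tG\in\cC$. Write $f=\cO(B)$ if $|\partial_\alpha^nf|\lesssim Bd^{-n/2}$ for $n=0,1,2$. This notation respects products and composition with holomorphic functions.

Suppose first that $|\G-\tG|<1$. We have $|J|\lesssim d^{1/2}$, $|J_\alpha|\lesssim1$ and $r\gtrsim d$. So Lemma \ref{mirror}(2,3) gives
\begin{gather*}
(\G-\tG)^{-1}=\cO(r^{-1}),\qquad p-\tilde p=\cO(\delta r^{1/2}),\qquad\lambda-\tilde\lambda=\cO(\delta r^{1/2}),\\
z-\tilde z=\tilde p\,(\G-\tG)(1+\eta),\qquad\eta=\cO(\delta r^{1/2}).
\end{gather*}
For the last relation, note that the $\alpha$-derivative of $z-\tilde z-\tilde p(\G-\tG)$ equals $J(p-\tilde p)$. The polar part of $\K$ contributes to $k$ the term
$$\frac1{\G-\tG}\Big(\frac{p^2}{\tilde p^{\,2}(1+\eta)}-1\Big)=\cO(\delta r^{-1/2}),$$
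and the regular part contributes $\cO(\delta)$. The kernel of \eqref{comm} is $\cO(\delta r^{-1/2})$ as well.

If $|\G-\tG|\ge1$, both kernels are $\cO(\delta)$. Indeed, $z-\tilde z=(\G-\tG)(1+O(\delta))$, and away from its poles $\K$ is bounded, with derivatives decaying exponentially at $\pm i\infty$.

By \eqref{log}, the functions $F$, $F^*$ and the two commutators are $\cO(\delta^2g_0d^{-1/4})$. So are $\Pi^*F_a$ and $\Pi^*F_b$, by \eqref{proj}. This proves \eqref{Salpha}. The chain rule, \eqref{B2} and $E\lesssim d^{1/2}$ then give \eqref{Sgamma}.
\end{proof}

\section{Dynamics along characteristics}\label{sec:dyn}

Put $\beta(t)=\delta^2+\delta e^{-t/2N}$. Since $t\lesssim T$, the integral of $\beta$ is $O(\delta)$.

\subsection{The stable component}

\begin{lemma}\label{stable}
On $D_t$ one has
$$|Y|\lesssim\beta,\qquad|Y_\G|\lesssim\beta d^{-1/4},\qquad|Y_{\G\G}|\lesssim\beta d^{-3/4}E^{-1}.$$
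Moreover, \eqref{B4} holds with an absolute constant.
\end{lemma}

\begin{proof}
We first estimate $Y$ on the real axis. By \eqref{real},
$$Y_t+\tfrac i2Y_\G=\Pi G,\qquad G=(\tfrac12-\lambda)|D|b+F_b.$$
Both sides are holomorphic in the lower half-plane. Therefore, for real $x$,
$$Y(t,x)=Y_0(x-it/2)+\int_0^t(\Pi G)(t-s,x-is/2)\,ds.$$
Lemma \ref{mirror}(1) and Proposition \ref{sources} give $|G|\lesssim\delta^2g_0d^{-1/4}$ on $\cC$. As $G$ is real on the real axis, $\Pi G=(\Pi^*G)^*$. So \eqref{proj}, Lemma \ref{int}(1) and \eqref{init} yield
\begin{equation}\label{Yreal}
|Y|\lesssim\delta^2,\qquad|Y_\G|\lesssim\delta^2d^{-1/4},\qquad|Y_{\G\G}|\lesssim\delta^2d^{-5/4}\qquad\text{for }y=0.
\end{equation}

Next, let $L=\partial_t-\mu\partial_\G$. By \eqref{sys},
$$LY=S_b,\qquad LY_\G=\mu_\G Y_\G+\partial_\G S_b,\qquad LY_{\G\G}=2\mu_\G Y_{\G\G}+\mu_{\G\G}Y_\G+\partial_\G^2S_b.$$
By \eqref{B4}, Lemma \ref{mirror}(2) and Proposition \ref{sources}, the right-hand sides are bounded by constant multiples of
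$$\delta^2g\,d^{-1/4}E^{-1},\qquad \delta^2g\,d^{-3/4}E^{-1},\qquad \delta^2g\,d^{-3/4}E^{-3}.$$
Integrate them along the ascending characteristic, using Lemma \ref{int}(2). We find that $Y$, $Y_\G$, $Y_{\G\G}$ differ from their values at its foot by $O(\delta^2)$, $O(\delta^2d^{-1/4})$, $O(\delta^2d^{-3/4}E^{-1})$.

If the foot is on the real axis, we apply \eqref{Yreal}. Otherwise the foot is at the initial time. Its height is then at most $h+\frac12$, and also at most $h-t/2+O(1)$. By \eqref{init}, the first bound shows that the values at the foot are at most an absolute multiple of $\delta$. The second shows that they are $O(\beta)$.
\end{proof}

\subsection{The unstable component}

\begin{lemma}\label{unstable}
Let $\rho_m=e^{-iv_m}$ and write labels as $\alpha=\alpha_m+u$. On $D_t$ one has
\begin{gather}
X=X_0(\alpha)+O(\delta^2),\qquad X_\alpha=X_0'(\alpha)+O(\delta^2),\qquad X_{\alpha\alpha}=X_0''(\alpha)+O(\delta^2d^{-1/4}),\label{Xest}\\
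\G=\alpha-\tfrac{it}2-i\delta t\rho_me^{-iu}+O(\delta),\label{Gest}\\
J=1-\delta t\rho_me^{-iu}+O(\delta),\qquad J_\alpha=i\delta t\rho_me^{-iu}+O(\delta).\label{Jest}
\end{gather}
At the vertices,
\begin{equation}\label{Xi}
\dot\Xi_m=\delta(1-\rho_m)+O(\beta).
\end{equation}
In particular, \eqref{B3} holds with an absolute constant.
\end{lemma}

\begin{proof}
Use $(t,\alpha)$ as coordinates. Then $\partial_tX=S_a$, so \eqref{Xest} follows from \eqref{Salpha} and Lemma \ref{int}(1).

Next, $\partial_t\G=\mu=-\frac i2e^{X+Z}$, where $Z=X^*-Y-Y^*$. Lemmas \ref{mirror}(1) and \ref{stable} give
$$|Z|\lesssim\beta+\delta g_0,\qquad|Z_\alpha|\lesssim\beta+\delta g_0Ed^{-1/2},\qquad|Z_{\alpha\alpha}|\lesssim(\beta+\delta g_0)d^{-1/2}.$$
Together with \eqref{Xest} this yields
\begin{equation}\label{odes}
\begin{aligned}
\partial_t\G&=-\tfrac i2(1+X_0)+O(\beta+\delta g_0),\\
\partial_tJ&=-\tfrac i2X_0'+O(\beta+\delta g_0Ed^{-1/2}),\\
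\partial_tJ_\alpha&=-\tfrac i2X_0''+O\big((\beta+\delta g_0)d^{-1/2}\big).
\end{aligned}
\end{equation}
Since $d\ge\min(1,\ym)$, each error term has time integral $O(\delta)$. By \eqref{init}, $X_0(\alpha)$ agrees with $2\delta\rho_me^{-iu}$ up to $O(\delta^2)$, together with two derivatives. This proves \eqref{Gest} and \eqref{Jest}.

At the vertex $\sigma_m$ we have $E\le j_m\lesssim\delta y_m$, $\ d\ge\min(1,y_m)$ and $g_0\lesssim e^{-y_m/N}$. So $g_0Ed^{-1/2}\lesssim\delta$, and $\partial_tJ=-\delta\rho_m+O(\beta)$ there. Since $y_m(0)=T/2+O(1)$, we also have $dj_m/dt=-\delta+O(\delta^2)$. This gives \eqref{Xi}.
\end{proof}

\subsection{The shape of the domain}

The errors in \eqref{Gest} and \eqref{Jest} are too large near a vertex, where $J$ is small. We improve them by integrating the estimate for $J_\alpha$ from the vertex.

Let $|\G-\sigma_m|\le1$. The \emph{standard path} from $\sigma_m$ to $\G$ follows the upper boundary to the point above $\G$, and then descends vertically. By \eqref{B1}, its length is $O(|\G-\sigma_m|)$. Also, the distance of each of its points from $\sigma_m$ is comparable to the arc length from $\sigma_m$. By \eqref{Gest} the other vertices are far from this path. So on it $E\lesssim E(t,\G)$, and by \eqref{B2}
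\begin{equation}\label{path}
\int|d\alpha|=\int\frac{|d\G|}{|J|}\lesssim E(t,\G).
\end{equation}

\begin{lemma}\label{shape}
The bounds \eqref{B1} and \eqref{B2} hold with absolute constants, and $\Re J\gtrsim E$.
\end{lemma}

\begin{proof}
Every label can be written as $\alpha_m+u$ with $u\in\cV$ and $|\Re u|\le3.2$. For labels on $\partial\cA$ we can take $u\in\partial\cV$. Let $\Phi$ be the model map with $j=j_m$. By \eqref{Gest}, $1-j=\delta t+O(\delta)$, so $\delta t\rho_m=1-j+O(\delta^{1/2})$. Hence \eqref{Gest} and \eqref{Jest} give
\begin{equation}\label{coarse}
\G-\sigma_m=\Phi(u)+O(\delta^{1/2}),\qquad J=\Phi'(u)+O(\delta^{1/2}),\qquad J_\alpha=\Phi''(u)+O(\delta^{1/2}).
\end{equation}
Neighboring vertices differ by $2\pi+O(\delta^{1/2})$, and $|\Re\Phi|\le4.2$. So all vertices other than $\sigma_m$ are at distance more than $1$ from $\G$. We claim that
\begin{equation}\label{fine}
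J=\Phi'(u)+O(\delta^{1/4}E),\qquad \G-\sigma_m=\Phi(u)+O\big(\delta^{1/4}\min(1,|\G-\sigma_m|)\big).
\end{equation}

If $|\G-\sigma_m|\ge1$, then $E=1$ and this follows from \eqref{coarse}. Otherwise use the standard path. At its starting point $J-\Phi'=\Xi_m=O(\delta^{1/4}j)$ by \eqref{mis}. Integrating $(J_\alpha-\Phi'')\,d\alpha$ and using \eqref{path} gives the first formula, at all points of the path. Integrating $(J-\Phi')\,d\alpha=(1-\Phi'/J)\,d\G$ then gives the second.

By \eqref{fine} and Lemma \ref{model},
$$E\asymp\min(1,|u|+j)\asymp|\Phi'|\asymp|J|\asymp\Re J$$
with absolute constants. Also $|J_\alpha|\le2$. This proves \eqref{B2}.

On the upper boundary $d\G/d\xi=(1\mp i/4)J$. By \eqref{fine} and Lemma \ref{model}, its real part is at least an absolute multiple of its modulus. So the boundary is a graph with an absolute Lipschitz constant. There $|\Phi|\le C(\xi^2+j^2)$, and $j^2\le j\lesssim\delta y_m$. Hence
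$$\Im\G\ge\tfrac12y_m+\tfrac1{80}\xi^2,\qquad|\Re\G-x_m|\le C(\xi^2+y_m),$$
with $C$ absolute. This proves \eqref{B1}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{boot}]
Take $M$ larger than twice the absolute constants in Lemmas \ref{stable}, \ref{unstable} and \ref{shape}, and then take $\delta$ small.
\end{proof}

\section{Collision with the real axis}

\subsection{Choice of the vertices}

Fix $M$ as in Proposition \ref{boot}, enlarged if necessary so that the extension is $M/2$-regular at $t=0$. By Lemma \ref{cont} of Appendix \ref{app}, an $M$-regular extension can be continued as long as $\ym$ stays away from zero. So Proposition \ref{boot} and continuity in $t$ show the following. For every $v$ there is an $M$-regular extension which lasts until either $\ym\to0$ or equality is reached in \eqref{mis}.

\begin{proposition}\label{shoot}
For some $v$ there is an $M$-regular extension on an interval $[0,T_*)$, such that $|\Xi_m|<\delta^{1/4}j_m$ for all $m$, and $\ym\to0$ as $t\to T_*$.
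\end{proposition}

\begin{proof}
Let $\chi_m=\Xi_m/(\delta^{1/4}j_m)$, and regard $v$ and $\chi$ as vectors in $\mathbb C^N$. Assume that the claim is false. Then for every $v$ there is a first time $t(v)$ at which $\max_m|\chi_m|=1$, and $\ym>0$ at that time.

Since $\Xi_m(0)=0$, equation \eqref{Xi} gives
\begin{equation}\label{Xiint}
\Xi_m=\delta t\,(1-e^{-iv_m})+O(\delta)=i\delta t\,v_m+O(\delta).
\end{equation}
If $|\chi_m|\ge1$, it follows that $j_m\lesssim\delta^{1/4}$, and so $t\ge T/2$. At such times $|\dot\Xi_m|\lesssim\delta^{3/2}$, whereas $\delta^{1/4}j_m$ decreases at a rate comparable to $\delta^{5/4}$. Thus $|\chi_m|$ has positive derivative whenever $|\chi_m|\ge1$.

The functions $\sigma_m(t)$ and $J(t,\alpha_m)$ depend continuously on $v$, uniformly in $t$ as long as $\ym$ stays away from zero. Indeed, the solution on the real axis does not depend on $v$. So two extensions agree on their common domain, and they have the same characteristics for common labels. For close values of $v$ there is a common label close to both vertices. By \eqref{B2}, both $\G$ and $J$ are Lipschitz functions of the label near a vertex, and the continuity follows.

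Together with the transversality shown above, this implies that $t(v)$ is continuous. We obtain a continuous map $v\mapsto\chi(t(v))$ from the polydisc $\{|v_m|\le\delta^{1/2}\}$ to $\mathbb C^N\setminus\{0\}$. At a boundary point of the polydisc, $|v_m|=\delta^{1/2}$ for some $m$. Then $\Re(\chi_m\,\overline{iv_m})>0$ by \eqref{Xiint}. So on the boundary this map is linearly homotopic to $v\mapsto iv$ in $\mathbb C^N\setminus\{0\}$. It therefore has degree one, and cannot extend to the polydisc without zeros. This is a contradiction.
\end{proof}

\subsection{The profile of the singularity}

\begin{theorem}\label{main}
For all $A$ and $N$ there is $T_0$ such that for $T\ge T_0$ the solution of \eqref{BR} with any Moore datum has the following properties.
\begin{enumerate}
\item It is analytic on $[0,T_*)$, where $T_*=T+O(1/T)$, and extends continuously to $t=T_*$. On $[0,T_*]$ one has $\|z_\G-1\|_{C^{1/2}}=O(1/T)$.
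\item At time $T_*$ it is analytic outside a non-empty set of at most $N$ points modulo $2\pi N$. Each of them lies within $O(1/T)$ of $2\pi\mathbb Z$.
\item At each such point $\G_*$, formulas \eqref{threehalves} and \eqref{profile} hold with $z_*=z(T_*,\G_*)$, $p_*=z_\G(T_*,\G_*)$, and
$$c=\sqrt2\,T^{-1}\big(1+O(1/T)\big),\qquad c_\pm=T^{-1}\big(1+O(1/T)\big).$$
\end{enumerate}
The constants in $O(\cdot)$ depend only on $A$ and $N$.
\end{theorem}

\begin{proof}
Take the extension of Proposition \ref{shoot}. On the real axis $|P|\lesssim\delta$ and $|P_\G|\lesssim\delta d^{-1/2}$, which gives the $C^{1/2}$ bound. Then $z_t$ is bounded by \eqref{BR}, so $z$ and $z_\G$ converge uniformly as $t\to T_*$. The solution is uniformly bounded in the wedges $W$. By Montel's theorem, the limit is analytic wherever $d(T_*,x)>0$. The remaining points are the limits $\G_*$ of those vertices for which $y_m\to0$.

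Fix such a vertex. For it $\Xi_m\to0$, and $T_*=T+O(1)$ by \eqref{Gest}. So \eqref{Xiint} gives $v_m=O(\delta)$. Now \eqref{Gest} with $u=0$ and $t\to T_*$ reads
$$\G_*=2\pi m+i\big(h-\tfrac12T_*-\delta T_*\big)+O(\delta).$$
Since $\G_*$ is real and $h=T/2+1$, we get $T_*=T+O(\delta)$ and $\G_*=2\pi m+O(\delta)$.

It remains to find the profile. By \eqref{Salpha} and \eqref{odes}, the time derivatives of $X_\alpha$ and $J_\alpha$ at a fixed label are $O\big(\min(1,T_*-t)^{-3/4}\big)$. For each $t<T_*$ these derivatives are continuous in the label. By dominated convergence, $X_\alpha$ and $J_\alpha$ have limits $X_1$ and $J_1$ as $(t,\alpha)\to(T_*,\alpha_m)$. By \eqref{Xest} and \eqref{Jest},
$$X_1=-2i\delta\,(1+O(\delta)),\qquad J_1=i+O(\delta).$$

Let $\G$ be real and let $(t,\G)\to(T_*,\G_*)$. By \eqref{path}, the labels on the standard path tend to $\alpha_m$. Integrating $d(J^2)=2J_\alpha\,d\G$ along this path, we obtain
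$$J^2=J(t,\alpha_m)^2+2J_1(\G-\sigma_m)(1+o(1))=2J_1(\G-\sigma_m)(1+o(1)).$$
The second equality holds because $|J(t,\alpha_m)|\lesssim y_m\le|\G-\sigma_m|$.

The H\"older bound of Lemma \ref{mirror}(3) shows that $\lambda(t,\sigma_m)\to1/(2|p_*|^2)$. Since $\dot\sigma_m=-i\lambda$, it follows that $i(\G-\sigma_m)=w(1+o(1))$, with $w$ as in \eqref{profile}. As $\Re J>0$, we conclude that $J=(2J_1/i)^{1/2}\sqrt w\,(1+o(1))$, with principal roots. Therefore
$$X_\G=\frac{X_\alpha}J=-\frac{ic}{\sqrt w}\,(1+o(1)),\qquad c=iX_1(2J_1/i)^{-1/2}=\sqrt2\,\delta\,(1+O(\delta)).$$
On the other hand, $Y_\G=O(|w|^{-1/4})$ by \eqref{B4}. On the real axis \eqref{ab} gives
$$P_\G=(i-1)\Re X_\G+(1+i)\Re Y_\G,$$
and \eqref{profile} follows.

Letting $t\to T_*$ in \eqref{profile}, we get, for $\G\to\G_*\pm0$,
$$P_\G(T_*,\G)=\pm(1-i)\,c_\pm|\G-\G_*|^{-1/2}(1+o(1)),\qquad c_\pm=\mp\Im\big(ce^{\mp i\pi/4}\big)=\delta(1+O(\delta)).$$
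Integrating, exponentiating and integrating again gives \eqref{threehalves}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
The substitution $(t,\G,z)\mapsto(Nt,N\G,Nz)$ preserves the Birkhoff--Rott equation and the function $z_\G$. After it the period is $2\pi N$, and the top frequency of the perturbation is $1$. A translation of $\G$ and $z$ makes $\gamma$ positive. The definition of $T$ then says that $\varepsilon\gamma e^h=2\delta$.

On the strip $|y|\le h+1$ we have $P=O(\delta)$, and $P$ differs from its linearization in $\varepsilon$ by $O(\delta^2)$. The harmonics below the top one are $O(\delta e^{-h/N})=O(\delta^2)$ there. Hence, by \eqref{cauchy},
$$X_0=\varepsilon\gamma e^{-i\G}+O(\delta^2)=2\delta e^{-i(\G-ih)}+O(\delta^2)\qquad\text{for }y\le h+1.$$
So the initial sheet is a Moore datum, with $A$ depending only on $\varphi$. All its sufficiently small holomorphic perturbations are Moore data with constant $2A$. Apply Theorem \ref{main} and undo the substitution, which multiplies $c$ and $c_\pm$ by $\sqrt N$.

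Finally, the curvature equals $\Im(z_{\G\G}/z_\G)/|z_\G|$, so its rate of growth follows from \eqref{profile}.
\end{proof}

\appendix
\section{Appendix: Continuation of holomorphic solutions}\label{app}

The upper boundary of $D_t$ is characteristic, so the Cauchy--Kovalevskaya theorem alone would shrink the domain too quickly. We use the classical theory of real hyperbolic systems instead.

\begin{lemma}\label{cont}
An extension exists on some interval $[0,t_1]$ with $t_1>0$. If an extension on $[0,t_1)$ is $M$-regular and $\ym$ is bounded away from zero, then it continues to an interval $[0,t_2]$ with $t_2>t_1$.
\end{lemma}

\begin{proof}
The first statement is proved in the same way as the second, with $t_1=0$. In the second, $d$ and $E$ are bounded away from zero. So the solution is holomorphic in a fixed strip, with $P=O(\delta)$. By Theorem \ref{CK} it continues past $t_1$ in a strip $|y|\le2\eta$. We regard its values on the real axis as known.

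For $y>0$, take the real axis as the contour in \eqref{cauchy}, \eqref{F} and \eqref{comm}. Supplement \eqref{sys} by the analytic continuations of \eqref{BR} and of its conjugate,
$$z^*_t=\frac1{2p}+\frac1{2\pi i}\int\K(z-\tilde z)\,d\tG,\qquad z_t=-\frac1{2q}-\frac1{2\pi i}\int\K(z^*-\tilde z^*)\,d\tG.$$
Here $p,q,\lambda$ are expressed through $X,Y$ and the known mirror parts. We obtain for $U=(X,Y,z,z^*)$ a local diagonal system
$$\partial_tU_n+\mu_n\partial_\G U_n=f_n,\qquad(\mu_1,\dots,\mu_4)=(\mu,-\mu,0,0).$$
The coefficients $\mu_n,f_n$ are functions of $(t,\G,U)$. They are smooth in $t$ and holomorphic in $(\G,U)$ near the graph of the solution over $\{y\ge\eta/2\}$, because $z-\tilde z=(\G-\tG)(1+O(\delta))$, and likewise for $z^*$.

On holomorphic functions, $\mu_n\partial_\G$ is the derivative along the real vector $(\Re\mu_n,\Im\mu_n)$. Replace it by this derivative. The result is a real symmetric hyperbolic system in $(t,x,y)$. The first two derivatives of $U$ are bounded by \eqref{B2}--\eqref{B4}. Higher derivatives satisfy linear equations along characteristics, with inflow data given by the solution in the strip. So they also stay bounded up to $t_1$.

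Extend $U(t_1,\cdot)$ smoothly across the Lipschitz upper boundary, and solve the real system for a short time. Move the upper boundary along the descending characteristics; for a short time it remains a Lipschitz graph. The other characteristics have velocities $i+O(\delta)$ and $i/2+O(\delta)$ relative to it. Hence the domain of dependence of a point of $D_t\cap\{y\ge\eta\}$ lies below the upper boundary and, for a short time, in $\{y>\eta/2\}$.

The function $\partial U/\partial\bar\G$ satisfies a linear homogeneous system along the same characteristics, and vanishes on $D_{t_1}$. So $U$ is holomorphic in $D_t\cap\{y\ge\eta\}$. By uniqueness for the real system, it agrees with the solution in the strip near $y=\eta$. Thus it is the analytic continuation of that solution, as desired.
\end{proof}

\end{document}
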